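\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ddiv}{div\,div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}[1]{\par\medskip\noindent\textsc{Proof of #1}\\}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\title{On Multivariate Convex Least Squares Estimation\\ when the Truth has Linear Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

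\begin{document}
\maketitle

\begin{abstract}
We determine the behavior of the convex least squares estimator (LSE) on a $d$-dimensional polytope when the true regression function is smooth and its Hessian has rank $k<d$. For $d\ge5$, the error is of exact order $n^{-2/(d+k)}$. After rescaling, it converges to a non-random, non-zero function, characterized by a variational problem along the directions in which the truth is linear. This gives the risk with its exact constant. It also shows that whenever $5\le k<d$, the LSE converges at a fixed smooth truth more slowly than the minimax rate for all bounded convex functions. For $d\le4$, in contrast, the LSE adapts to the rank and attains the rate $n^{-2/(k+4)}$ up to a logarithmic factor. When the truth is affine, the pointwise rate is $n^{-1/2}$ for $d\le3$, and is exactly $n^{-2/d}$ at almost every point for $d\ge5$.
\end{abstract}

\tableofcontents

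\section{Introduction}
Convexity is one of the few assumptions under which a regression function can be estimated by plain least squares, with no bandwidth or penalty to select. On the real line, the local behavior of the least squares estimator (LSE) is well understood. Groeneboom, Jongbloed and Wellner (2001) found its limit at points of positive curvature, where the rate is $n^{-2/5}$. Chen and Wellner (2016) showed that the rate improves to $n^{-1/2}$ inside an interval on which the truth is linear, with a random limit built from integrated Brownian motion. So in one variable, the LSE takes full advantage of linearity without being told of it.

A convex function $r_0$ of $d$ variables can be linear in more than one way. We consider two situations:
\begin{itemize}
\item[1.] $r_0$ is affine on its domain, or on each of finitely many pieces;
\item[2.] through each point, $r_0$ is linear in $d-k$ directions and curved in the other $k$, so that its Hessian has rank $k<d$.
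\end{itemize}
The second situation arises with irrelevant covariates, in partially linear and multi-index models, and for production functions with constant returns to scale. In the last example the linear directions change from point to point. Our aim is to find out how the LSE responds to such structure.

We prove that the answer changes completely at dimension five. Let the domain be a polytope and let $\hat r_n$ be the LSE over all convex functions. If $d\le4$, then $\hat r_n$ converges at the rate $n^{-2/(k+4)}$, up to a logarithmic factor. This is the rate for a convex function of $k$ variables. If $d\ge5$, then
\[
n^{2/(d+k)}(\hat r_n-r_0)\longrightarrow v
\]
in $L^2$, where $v$ is a \emph{non-random, non-zero} function. It is the unique solution of a concave maximization problem involving its Hessian determinant along the linear directions of $r_0$. The law of the errors, of which we require only a finite variance, enters through a single constant. The result applies to every real-analytic convex function with identically vanishing Hessian determinant. For affine and piecewise affine truths the convergence is locally uniform, at the rate $n^{-2/d}$. Moreover, we show that the pointwise $n^{-1/2}$ rate of Chen and Wellner (2016) persists for affine truths when $d=2,3$.

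These results give the exact risk of the LSE at a fixed truth, in a regime where the entropy integral diverges. They also show that linear directions can be harmful. The minimax rate for bounded convex functions on a polytope is $n^{-2/(d+4)}$, and $n^{-2/(d+k)}$ is slower as soon as $k\ge5$. Thus the LSE misses the minimax rate at $x_1^2+\dots+x_5^2$ on $[0,1]^6$, and at every Cobb--Douglas function with constant returns and six or more inputs. We do not treat nonsingular Hessians, and we do not identify a limit for $2\le d\le4$. For $k\ge1$ our convergence is in $L^2$, not at a prescribed point.

Consistency of the multivariate LSE was proved by Seijo and Sen (2011) and Lim and Glynn (2012). Han and Wellner (2016) found the minimax rates, and proved adaptive upper bounds at piecewise affine truths for a version of the LSE constrained to be bounded. The closest work to ours is that of Kur, Gao, Guntuboyina and Sen (2024). They proved that for $d\ge5$ the worst-case squared error of several convex LSEs is $n^{-2/d}$ up to logarithms. Their least favorable functions are piecewise affine with about $\sqrt n$ pieces, and so change with $n$. For the unrestricted LSE on a lattice, they bounded the squared error at a fixed piecewise affine truth by $n^{-4/d}$ times a power of $\log n$, and they left rates under random design open. We know of no published result that gives the rate $n^{-2/(d+k)}$ for $k\ge1$, or the limit $v$.

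For related adaptation results, see Guntuboyina and Sen (2015) and Bellec (2018) in one variable, Feng et al.\ (2021) for log-concave densities, and Han et al.\ (2019) for isotonic regression with irrelevant variables. Kur, Putterman and Rakhlin (2023) showed in general that suboptimality of least squares over a convex class is due to bias. Several ideas in our proofs come from other fields. We obtain the limiting constant by superadditivity, as in stochastic homogenization (Dal Maso and Modica, 1986) and Euclidean matching (Barthe and Bordenave, 2013), and we match it from above by a blow-up argument in the style of Fonseca and M\"uller (1992). The determinant appears through affine invariance, as it does in affine surface area, whose representation as an infimum (Lutwak, 1991) has a counterpart below. Our cells near the boundary are variants of Macbeath regions (B\'ar\'any and Larman, 1988).

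The paper is laid out as follows. Section~\ref{S:high} treats $d\ge5$. We begin with an affine truth in Section~\ref{S:special}, prove the main theorem in Section~\ref{S:general}, and turn to piecewise affine truths in Section~\ref{S:pieces}. Section~\ref{S:low} treats $d\le4$. The more technical proofs are collected in the appendices.

\section{Estimation in five or more dimensions}\label{S:high}
Let $\Omega\subset\RR^d$ be a compact convex polytope with non-empty interior $\Omega^\circ$. We observe $Y_i=r_0(X_i)+\eps_i$ for $i=1,\dots,n$, where $r_0$ is convex and
\begin{enumerate}[(i)]
\item the $X_i$ are independent and identically distributed (IID) with law $P$, whose density $p$ is continuous and strictly positive on $\Omega$;
\item the $\eps_i$ are IID, independent of the design, with mean zero and variance $\sigma^2\in(0,\infty)$.
\end{enumerate}
The LSE $\hat r_n$ is any measurably chosen minimizer of $\sum_i(Y_i-r(X_i))^2$ over all convex $r:\Omega\to\RR$.

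We write $\PP_n$ for the empirical measure, and $\|\cdot\|_n$ and $\|\cdot\|$ for the norms of $L^2(\PP_n)$ and $L^2(P)$. The open unit ball is $B$, the volume of a set $E$ is $|E|$, and inequalities between symmetric matrices refer to the positive semidefinite order. Constants $c,C>0$ depend only on $\Omega$, $p$, $r_0$ and the error law, unless indicated by a subscript. In this section $d\ge5$.

\subsection{A special case}\label{S:special}
We first introduce the constant through which the errors act. For an open ellipsoid $O$ and a positive definite matrix $A$, let $\cD(O,A)$ be the set of functions $w$ on $\RR^d$ that vanish outside $O$ and for which $w(x)+x^TAx/2$ is convex. Such a $w$ satisfies $D^2w\ge-A\one_O$ in the sense of distributions. With $\{Z_i\}$ a Poisson process of intensity $\lambda$ on $\RR^d$, independent of the errors, put
\begin{equation}\label{E:kappa}
\Gamma(O,A,\lambda)=\EE\sup_{w\in\cD(O,A)}\sum_i\eps_iw(Z_i),\qquad
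\kappa=\sup_O\frac{\Gamma(O,I,1)}{|O|}.
\end{equation}
Lemma~\ref{L:kappa} shows that $0<\kappa<\infty$. The constant depends only on $d$ and the error law.

\begin{thm}[Pointwise limit]\label{T:affine}
Suppose that $r_0$ is affine. The functional
\[
u\longmapsto\kappa\int_\Omega p^{1-2/d}(\det D^2u)^{1/d}\,dx-\tfrac12\|u\|^2,
\]
where $D^2u$ is the Alexandrov Hessian, has a unique maximizer $v$ among convex $u\in L^2(P)$, and $v\ne0$ almost everywhere. For every compact $W\subset\Omega^\circ$,
\[
\sup_{x\in W}\big|n^{2/d}(\hat r_n(x)-r_0(x))-v(x)\big|\stackrel p\to0.
\]
At each $x\in\Omega^\circ$ where $v$ is differentiable, $n^{2/d}(\nabla\hat r_n(x)-\nabla r_0(x))\stackrel p\to\nabla v(x)$ for any choice of subgradient.
\end{thm}

\begin{pf}{Theorem~\ref{T:affine}}
Apply Theorems~\ref{T:char} and~\ref{T:main} below with $k=0$. For convex functions, local $L^2$ convergence implies locally uniform convergence, and hence convergence of subgradients wherever the limit is differentiable. Adding constants to $v$ shows that $\int v\,dP=0$. As $v$ is not identically zero, $\inf v<0$. A level set of a convex function above its infimum is null, so $|\{v=0\}|=0$.
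\end{pf}

\subsection{More general settings}\label{S:general}
We now assume that
\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item $r_0$ is convex and $C^\infty$ on an open convex set $U\supset\Omega$, and its Hessian $H$ has rank $k$ almost everywhere in $U$, where $0\le k\le d-1$.
\end{enumerate}
Since the rank is lower semicontinuous, it is at most $k$ everywhere, and the set $R\subset U$ where it equals $k$ is open. Put $\Omega_0=R\cap\Omega^\circ$. For $x\in R$, let $Q(x)$ be the orthogonal projection onto $\ker H(x)$, and let $\Pi(x)=I-Q(x)$. By Lemma~\ref{L:leaf}, $r_0$ is affine on $U\cap(x+\ker H(x))$. We call this set the \emph{leaf} through $x$.

\subsubsection{Rate of convergence}
The following notation is used in every dimension:
\begin{gather*}
t=n^{-2/(k+\max(d,4))},\qquad \cK_n=\{u:r_0+tu\text{ is convex on }\Omega\},\\
\GG_n(u)=\frac1{nt}\sum_{i=1}^n\eps_iu(X_i),\qquad M_n(u)=\GG_n(u)-\tfrac12\|u\|_n^2.
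\end{gather*}
The rescaled error $\hat u_n=(\hat r_n-r_0)/t$ maximizes $M_n$ over the convex set $\cK_n$. Writing $m_n=M_n(\hat u_n)$, we therefore have
\begin{equation}\label{E:strong}
m_n-M_n(u)\ge\tfrac12\|\hat u_n-u\|_n^2\qquad\text{for all }u\in\cK_n.
\end{equation}

The exponent has a simple explanation. Where a convex function has Hessian $A$, it can be perturbed so as to correlate with the errors by an amount of order $n^{-2/d}(\det A)^{1/d}$. At $r_0$ this vanishes. Bending $r_0$ by an amount $t$ in its linear directions raises it to $n^{-2/d}t^{(d-k)/d}$, at a cost of order $t^2$. The two balance when $t=n^{-2/(d+k)}$.

Below, $\zeta_n$ denotes non-negative random variables with $\EE\zeta_n^2\to0$. They may change from one occurrence to the next, and never depend on the element of $\cK_n$ under consideration.

\begin{prop}[Coarse bounds]\label{P:coarse}
There are $C,\theta>0$ and events $\cA_n$, determined by the design and with $\Pr(\cA_n^c)\le Cn^{-10}$, such that the following hold on $\cA_n$, simultaneously for all $u\in\cK_n$.
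\begin{enumerate}[(a)]
\item For any non-random measurable $\psi_n:\Omega\to[-1,1]$,
\[
|\GG_n(\psi_nu)|\le\Big\{C\Big(\int|\psi_n|\Big)^\theta+\zeta_n\Big\}(1+\|u\|_n).
\]
\item For any $u_0\in C^\infty(\Omega)$, compact $W\subset\Omega_0$ and $\delta>0$, and for all large $n$,
\[
\int_W(u-u_0)^2\,dx\le\delta+C\|u-u_0\|_n^2.
\]
\item For any $b\in C_c(\Omega_0)$ and all large $n$, $|(\PP_n-P)(bu)|\le\zeta_n(1+\|u\|_n)$.
\end{enumerate}
\end{prop}

The proof is in Appendix I. Since $m_n\ge M_n(0)=0$, we have $\frac12\|\hat u_n\|_n^2\le\GG_n(\hat u_n)$. We use (a) with $\psi_n=1$ on $\cA_n$, and the Cauchy--Schwarz bound $\|\hat u_n\|_n^2\le4(nt^2)^{-1}\sum_i\eps_i^2$ on its complement. This gives
\begin{equation}\label{E:UI}
m_n+\|\hat u_n\|_n^2\le C+\zeta_n^2.
\end{equation}
In particular the risk is $O(n^{-4/(d+k)})$, with no logarithmic factor.

\subsubsection{Asymptotic limit}
Let $\cK$ be the cone of $u\in L^2(P)$ such that $Q\,D^2u\,Q\ge0$ as a distribution on $\Omega_0$. This expresses convexity along the leaves. For $u\in\cK$, the distribution $Q\,D^2u\,Q$ is a matrix-valued Radon measure. Let $h_u$ be the density of its absolutely continuous part, and define
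\[
J(u)=\kappa\int_{\Omega_0}p^{1-2/d}\det(H+h_u)^{1/d}\,dx,\qquad M(u)=J(u)-\tfrac12\|u\|^2.
\]
Here $\det(H+h_u)$ is the product of the non-zero eigenvalues of $H$, times the Hessian determinant of $u$ along the leaf. Thus $J$ is concave, and $J(\lambda u)=\lambda^{1-k/d}J(u)$ for $\lambda>0$.

\begin{thm}[Characterization of the limit]\label{T:char}
The functional $M$ is finite on $\cK$ and has a unique maximizer $v$. Moreover, $\|v\|^2=(1-k/d)J(v)>0$.
\end{thm}

Our main result is the following.

\begin{thm}[Exact rate and limit]\label{T:main}
Let $d\ge5$ and assume (i)--(iii). Then
\[
\EE\big\|n^{2/(d+k)}(\hat r_n-r_0)-v\big\|_n^2\to0,
\]
and $n^{2/(d+k)}(\hat r_n-r_0)\to v$ in $L^2(W)$ in probability, for every compact $W\subset\Omega_0$. In addition,
\[
\EE\|\hat r_n-r_0\|_n^2\sim\|v\|^2n^{-4/(d+k)},\qquad
\EE\,\frac1n\sum_{i=1}^n\eps_i\hat r_n(X_i)\sim\frac d{d-k}\,\|v\|^2n^{-4/(d+k)}.
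\]
\end{thm}

The proof rests on matching upper and lower bounds for $\GG_n$. Put $\Lambda(x)=\sqrt t\,\Pi(x)+Q(x)$, so that $\Lambda H\Lambda=tH$. For a continuous field $S$ of positive semidefinite matrices with compact support in $\Omega_0$, let
\[
e(S)=\big|\{x\in\Omega:d\,(\det S(x))^{1/d}\le\kappa\,p(x)^{1-2/d}\}\big|.
\]
We write $\ddiv S=\sum_{i,j}\partial_i\partial_jS_{ij}$.

\begin{prop}[Upper bound]\label{P:upper}
Let $S$ be such a field, of class $C^\infty$. For large $n$, on $\cA_n$, every $u\in\cK_n$ satisfies
\[
\GG_n(u)\le\int\tr(SH)\,dx+\int u\,\ddiv(\Lambda S\Lambda)\,dx+\{Ce(S)^\theta+\zeta_n\}(1+\|u\|_n).
\]
The constant $C$ does not depend on $S$.
\end{prop}

Let $\cU\subset\cK$ consist of the functions $u_1+\eta|x|^2$, where $\eta>0$, the function $u_1\in C^\infty(\Omega)$ is supported in a compact subset of $R\cap\Omega$, and $Q\,D^2u_1\,Q\ge0$.

\begin{prop}[Lower bound]\label{P:lower}
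Let $u\in\cU$ and $\delta>0$. There are random functions $w_n$, vanishing outside a fixed compact subset of $\Omega^\circ$, such that $|w_n|\le\delta$, $u+w_n\in\cK_n$ for large $n$, and
\[
\liminf_n\EE\,\GG_n(u+w_n)\ge J(u)-\delta.
\]
\end{prop}

\begin{lem}\label{L:approx}
$\sup_{\cU}M=\sup_{\cK}M$.
\end{lem}

These three statements are proved in Appendix III.

\begin{pf}{Theorems~\ref{T:char} and~\ref{T:main}}
Let $m^*=\sup_\cK M$. Proposition~\ref{P:lower} and Lemma~\ref{L:approx} give
\begin{equation}\label{E:liminf}
\liminf_n\EE m_n\ge m^*.
\end{equation}
By \eqref{E:UI}, $m^*$ is finite.

\smallskip\noindent\emph{Step 1: weak limits.}
Fix a countable family $\mathcal S$ of smooth fields as in Proposition~\ref{P:upper}, such that every continuous field of this kind is a uniform limit of members of $\mathcal S$ with supports in a common compact subset of $\Omega_0$. Fix also a countable family $\mathcal B\subset C_c(\Omega_0)$ that is dense in $L^2(P)$. Every subsequence has a further subsequence along which, almost surely:
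\begin{itemize}
\item $\cA_n$ occurs eventually, and $\PP_nb^2\to Pb^2$ for all $b\in\mathcal B$;
\item all the variables $\zeta_n$ attached to \eqref{E:UI}, to $S\in\mathcal S$ and to $b\in\mathcal B$ tend to zero.
\end{itemize}
Fix such a realization. By \eqref{E:UI} and Proposition~\ref{P:coarse}(b), $\limsup\int_W\hat u_n^2\le C$ for every compact $W\subset\Omega_0$. So we can pass to a subsequence along which $m_n$ tends to its limit superior and $\hat u_n$ converges weakly in $L^2_{\rm loc}(\Omega_0)$ to some $u\in L^2(P)$. We claim that
\begin{equation}\label{E:limsup}
u\in\cK\qquad\text{and}\qquad\lim m_n\le M(u).
\end{equation}

For a smooth field $S$, the sum of the two integrals in Proposition~\ref{P:upper}, evaluated at $\hat u_n$, is the integral of $\Lambda S\Lambda$ against the non-negative measure $D^2\hat u_n+H/t$. Since $\ddiv(\Lambda S\Lambda)\to\ddiv(QSQ)$ uniformly, this sum converges to $\int\tr(S\,d\nu)$, where $\nu=H+Q\,D^2u\,Q$. Hence $\nu\ge0$. Replacing $S$ by $QSQ$ shows that $u\in\cK$. We also obtain
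\begin{equation}\label{E:dual}
\limsup\GG_n(\hat u_n)\le\int\tr(S\,d\nu)+Ce(S)^\theta
\end{equation}
for $S\in\mathcal S$. As $e$ is upper semicontinuous under uniform convergence, \eqref{E:dual} extends to all continuous fields.

Let $\eta>0$ and $h=H+h_u$. By Lusin's theorem there is a compact $W\subset\Omega_0$ with $|\Omega\setminus W|<\eta$, on which $h$ is continuous and which carries none of the singular part of $\nu$. On $W$ define
\[
S=(1+\eta)\frac\kappa d\,p^{1-2/d}\det(h+\eta I)^{1/d}(h+\eta I)^{-1}.
\]
Extend $S$ to a continuous positive semidefinite field, and multiply it by cut-off functions decreasing to $\one_W$. Each resulting field has $e(S)<\eta$, so \eqref{E:dual} gives
\[
\limsup\GG_n(\hat u_n)\le(1+\eta)\kappa\int p^{1-2/d}\det(h+\eta I)^{1/d}\,dx+C\eta^\theta.
\]
We now let $\eta\to0$. Dominated convergence applies, because $\det(h+I)^{1/d}$ is integrable, as we check next. Fix any $\lambda>0$. Since $\det(H+h_u+\lambda Q)=\det(H+h_{u+\lambda|x|^2/2})$ and $m^*<\infty$, the function $\det(h+\lambda Q)^{1/d}$ is integrable. To avoid any loss from the small eigenvalues of $H$, we run the construction above with $h+\eta Q$ in place of $h+\eta I$. This matrix is positive definite and continuous on $W$, the same computation applies, and the integrand is now dominated by $\det(h+Q)^{1/d}$. Only this second version is needed, and it yields
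\[
\limsup\GG_n(\hat u_n)\le J(u).
\]

Finally, for $b\in\mathcal B$, Proposition~\ref{P:coarse}(c) gives
\[
\|\hat u_n\|_n^2\ge2\PP_n(b\hat u_n)-\PP_nb^2\to2P(bu)-Pb^2.
\]
Taking the supremum over $b$ yields $\liminf\|\hat u_n\|_n^2\ge\|u\|^2$, and \eqref{E:limsup} follows.

\smallskip\noindent\emph{Step 2: the maximizer.}
By Step 1, $(m_n-m^*)_+\to0$ in probability. Together with \eqref{E:UI} and \eqref{E:liminf}, this gives $m_n\to m^*$ in $L^1$. Running Step 1 along a subsequence on which $m_n\to m^*$ almost surely produces some $v\in\cK$ with $M(v)=m^*$. Since $J$ is concave,
\begin{equation}\label{E:strong2}
m^*-M(u)\ge\tfrac12\|u-v\|^2\qquad\text{for all }u\in\cK,
\end{equation}
so $v$ is unique. We have $M(\lambda|x|^2)>0$ for small $\lambda>0$ and $M(0)=0$, so $v\ne0$. Differentiating $M(\lambda v)$ at $\lambda=1$ completes the proof of Theorem~\ref{T:char}.

\smallskip\noindent\emph{Step 3: convergence.}
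Take $u\in\cU$ and apply \eqref{E:strong} to the function $u+w_n$ of Proposition~\ref{P:lower}. Letting $n\to\infty$ and then $\delta\to0$, we find
\[
\limsup_n\EE\|\hat u_n-u\|_n^2\le2\{m^*-M(u)\}.
\]
By \eqref{E:strong2}, $\EE\|u-v\|_n^2=\|u-v\|^2$ obeys the same bound. The right-hand side can be made arbitrarily small by Lemma~\ref{L:approx}. Hence $\EE\|\hat u_n-v\|_n^2\to0$. Proposition~\ref{P:coarse}(b), with $u_0=u$, gives the convergence in $L^2(W)$. Lastly,
\[
\EE\,\GG_n(\hat u_n)=\EE m_n+\tfrac12\EE\|\hat u_n\|_n^2\to J(v),
\]
which is the final assertion.
\end{pf}

\subsubsection{Consequences}
For Gaussian errors, Han and Wellner (2016) showed that the minimax squared error in $L^2(P)$ over uniformly bounded convex functions on a polytope is of order $n^{-4/(d+4)}$. Theorem~\ref{T:main} immediately gives the following comparison.

\begin{cor}[Suboptimality at a fixed truth]\label{C:sub}
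Assume (i)--(iii) with $5\le k\le d-1$. Then, for every choice of the LSE, both $n^{4/(d+4)}\|\hat r_n-r_0\|_n^2$ and $n^{4/(d+4)}\|\hat r_n-r_0\|^2$ tend to infinity in probability.
\end{cor}

For example, let $r_0(x)=-\prod_jx_j^{a_j}$ with $a_j>0$ and $\sum_ja_j=1$, on a polytope in the open positive orthant. Then $k=d-1$ and the leaves are rays. The exact rate is $n^{-2/(2d-1)}$.

As a second example, let the design be uniform on $\Omega_1\times\Omega_2\subset\RR^k\times\RR^{d-k}$. Let $r_0(y,z)=g(y)$, with $D^2g$ positive definite on $\Omega_1$, and put $a=(\det D^2g)^{1/(d+k)}$. For smooth $u$, homogeneity gives
\[
M(u)=\int a(y)^2M_*\big(u(y,\cdot)/a(y)\big)\,dy,\qquad
M_*(w)=\int_{\Omega_2}\Big\{\kappa p^{1-2/d}(\det D^2w)^{1/d}-\frac p2w^2\Big\}dz.
\]
Hence $v(y,z)=a(y)v_*(z)$, where $v_*$ is the $L^2$ limit of the smooth maximizing sequences of $M_*$. The LSE thus invents a convex effect of the irrelevant covariates. Its shape does not depend on $g$, and its size grows with the curvature of $g$.

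For Gaussian errors, $\sigma^{-2}\EE\sum_i\eps_i\hat r_n(X_i)$ is the number of degrees of freedom of the LSE (Meyer and Woodroofe, 2000). Theorem~\ref{T:main} shows that the ratio of the risk to $\sigma^2/n$ times this number tends to $1-k/d$, whatever the truth, the polytope and the design density.

\subsection{Several linear components}\label{S:pieces}
Suppose now that $r_0=\max_j\ell_j$ for finitely many distinct affine functions $\ell_j$, where each $\Omega_j=\{x\in\Omega:r_0(x)=\ell_j(x)\}$ has non-empty interior. The arguments for Section~\ref{S:general} never use that $p$ integrates to one over $\Omega$. They therefore apply to each $\Omega_j$, with $k=0$, if the observations outside $\Omega_j$ are ignored. Let $v_j$ be the corresponding limit, and put $v=\sum_jv_j\one_{\Omega_j^\circ}$.

\begin{thm}[Piecewise affine truth]\label{T:pieces}
Let $d\ge5$ and assume (i) and (ii). Then $\EE\|n^{2/d}(\hat r_n-r_0)-v\|_n^2\to0$. Moreover, $n^{2/d}(\hat r_n-r_0)\to v$ in probability, uniformly on compact subsets of $\bigcup_j\Omega_j^\circ$.
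\end{thm}

\begin{pf}{Theorem~\ref{T:pieces}}
Here $t=n^{-2/d}$. Let $M_j$, $m_j^*$ and $\cU_j$ refer to $\Omega_j$. Every $u\in\cK_n$ is convex on each piece, so $\limsup\EE m_n\le\sum_jm_j^*$.

Take $u_j\in\cU_j$ and $\delta\in(0,1)$, and let $w_{n,j}$ be given by Proposition~\ref{P:lower}. The convex function $u_j+w_{n,j}$ agrees with $u_j$ near $\partial\Omega_j$. Its Lipschitz constant is therefore bounded independently of $n$, and it has a convex extension $\tilde u_{n,j}$ to $\Omega$ that is uniformly bounded. Put
\[
u_n=t^{-1}\big\{\max_j(\ell_j+t\tilde u_{n,j})-r_0\big\}\in\cK_n.
\]
This function is uniformly bounded. On $\Omega_j$ it is convex, and it equals $u_j+w_{n,j}$ outside a non-random set of volume $O(t)$. By Proposition~\ref{P:coarse}(a), applied to both functions on each piece, this set contributes $o(1)$ to $\EE M_n(u_n)$. Hence $\liminf\EE M_n(u_n)\ge\sum_jM_j(u_j)-O(\delta)$. Step 3 of the previous proof now gives convergence in $\|\cdot\|_n$ and in $L^2_{\rm loc}(\Omega_j^\circ)$. Convexity makes the latter locally uniform.
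\end{pf}

\section{Estimation in at most four dimensions}\label{S:low}
In low dimensions, linear directions help. For $k\ge1$, the power of $n$ in the next theorem is the minimax rate for convex functions of $k$ known variables.

\begin{thm}[Adaptation to the rank]\label{T:low}
Assume (i)--(iii). For $n\ge2$,
\[
\EE\|\hat r_n-r_0\|_n^2\le Cn^{-4/(k+4)}\times\begin{cases}(\log n)^d,&d\le3,\\(\log n)^6,&d=4.\end{cases}
\]
\end{thm}

For an affine truth and $d\le3$, the logarithms disappear away from the boundary. The univariate argument of Chen and Wellner (2016) relies on Marshall's lemma. We use instead a perturbation of the LSE by a concave power of itself.

\begin{thm}[Pointwise rate of convergence]\label{T:rootn}
Let $d\le3$, assume (i) and (ii), and let $r_0$ be affine. For every compact $W\subset\Omega^\circ$,
\[
\sup_{x\in W}\big\{|\hat r_n(x)-r_0(x)|+|\nabla\hat r_n(x)-\nabla r_0(x)|\big\}=O_p(n^{-1/2}).
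\]
\end{thm}

Both theorems are proved in Appendix IV.

\section{Appendices: proofs}
\subsection{Appendix I: cells and coarse bounds}
The lemmas of this appendix hold in every dimension. Write
\[
g_x(y)=r_0(y)-r_0(x)-\nabla r_0(x)^T(y-x)\ge0.
\]
The first lemma is a convex case of a classical fact (Hartman and Nirenberg, 1959).

\begin{lem}\label{L:leaf}
For $x\in R$, the set $F=\{y\in U:\nabla r_0(y)=\nabla r_0(x)\}$ equals $U\cap(x+\ker H(x))$. It is contained in $R$, and $Q$ is constant on it.
\end{lem}
\begin{pf}{Lemma~\ref{L:leaf}}
The set $F=\{g_x=0\}$ is convex and closed in $U$. By the constant rank theorem, near $x$ it is a manifold with tangent space $\ker H(x)$. So its affine hull is $x+\ker H(x)$, and $x$ lies in its relative interior.

Given $b\in F$, write $x=(1-\lambda)a+\lambda b$ with $a\in F$ and $\lambda\in(0,1)$. Then $g_x(x+\lambda h)\le\lambda g_x(b+h)$ for small $h$, whence $\lambda H(x)\le H(b)$. Thus $b\in R$, and the first paragraph applies at $b$. It follows that $\ker H(b)=\ker H(x)$, and that $F$ is both open and closed in the convex set $U\cap(x+\ker H(x))$.
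\end{pf}

Let $x\in R\cap\Omega$, $x+h\in\Omega$ and $|\Pi(x)h|\le c$. Then $x+Q(x)h$ lies in a fixed compact neighborhood of $\Omega$ inside $U$, and hence on the leaf of $x$. Taylor's formula at that point gives
\begin{equation}\label{E:flat}
g_x(x+h)\le C|\Pi(x)h|^2.
\end{equation}

We use two families of ellipsoids. The first covers all of $\Omega^\circ$. For $x\in\Omega^\circ$, define the symmetric convex body
\[
L_x=\{h:x\pm h\in\Omega,\ r_0(x+h)+r_0(x-h)-2r_0(x)\le t\}.
\]
Let $E_x$ be $1/32$ times the interior of its John ellipsoid, and let $\varphi_x=\one_{x+E_x}/|E_x|$. Note that $0\le g_x\le t$ on $x+L_x$. Let $z_j(x)$ be the distance from $x$ to the hyperplane of the $j$th facet, and let $a_j$ be the unit normal of that facet. Put $V(x)=\min_I\prod_{j\in I}z_j(x)$, where $I$ ranges over the sets of $d$ facets with linearly independent normals. Using $(z_j)_{j\in I}$ as coordinates, we see that
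\begin{equation}\label{E:V}
|\{V\le s\}|\le Cs\log^{d-1}(e/s),\qquad0<s\le1.
\end{equation}
In particular $\int V^{-a}<\infty$ for all $a<1$. This is where we need $\Omega$ to be a polytope.

\begin{lem}\label{L:E}
\begin{enumerate}[(a)]
\item If $y\in x+4E_x$, then $E_x\subset4\sqrt d\,E_y$ and $E_y\subset4\sqrt d\,E_x$.
\item On $\Omega^\circ$, $\omega(y):=\int\varphi_x(y)\,dx\ge c$ and $\int\one_{x+4E_x}(y)|E_x|^{-1}dx\le C$.
\item For $x\in\Omega_0$, $N_x:=n|E_x|\ge c\,t^{-\max(d,4)/2}V(x)$.
\end{enumerate}
\end{lem}
\begin{pf}{Lemma~\ref{L:E}}
Let $y\in x+L_x/2$ and $h\in L_x/2$. Then $y\pm h\in x+L_x$, and the second difference of $r_0$ at $y$ with step $h$ is at most $g_x(y+h)+g_x(y-h)\le2t$. By convexity $h/2\in L_y$, so $L_x/4\subset L_y$. If $y\in x+L_x/8$, it follows that $x\in y+L_y/2$, and so also $L_y/4\subset L_x$. John's theorem now gives (a).

By (a), the set of $x$ with $y\in x+4E_x$ lies in $y+16\sqrt d\,E_y$, and on it $|E_x|$ is comparable with $|E_y|$. Also, the set of $x$ with $y\in x+E_x$ contains $y+E_y/(4\sqrt d)$. This proves (b).

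For (c), let $G=\sum_ja_ja_j^T/z_j(x)^2$, so that $G\ge cI$. By \eqref{E:flat}, $L_x$ contains the ellipsoid $\{h:h^T(G+Ct^{-1}\Pi(x))h\le1\}$. Since $\Pi$ has rank $k$, the Cauchy--Binet formula gives
\[
\det(G+Ct^{-1}\Pi)\le Ct^{-k}\det G\le Ct^{-k}V^{-2}.
\]
Thus $|E_x|\ge ct^{k/2}V(x)$. Finally, $nt^{k/2}=t^{-\max(d,4)/2}$.
\end{pf}

The second family is adapted to a matrix field. Let $W\subset\Omega_0$ be compact, and let $A$ be a continuous positive definite field on a neighborhood of $W$. For $\rho>0$ put
\[
A_t=\Lambda A\Lambda,\qquad F_x=\rho A_t(x)^{1/2}B.
\]
Note that $\det A_t=t^k\det A$. So for fixed $\rho$, the quantity $n|F_x|$ grows like a power of $n$.

\begin{lem}\label{L:F}
Let $\delta\in(0,1)$. For all sufficiently small $\rho$ and all $t\le1$, the following hold. For $x\in W$ and $y\in x+4F_x$, we have $y\in\Omega_0$, $g_x(y)\le C_A\rho^2t$, and
\[
(1+\delta)^{-1}\le p(y)/p(x)\le1+\delta,\qquad(1+\delta)^{-1}A_t(x)\le A_t(y)\le(1+\delta)A_t(x).
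\]
Moreover, $\int_W\one_{x+jF_x}(y)|F_x|^{-1}dx\le j^d(1+\delta)^d$ for $j\in\{1,4\}$ and all $y$.
\end{lem}
\begin{pf}{Lemma~\ref{L:F}}
Put $h=y-x$. Then $|h|\le C_A\rho$ and $|\Pi(x)h|\le C_A\rho\sqrt t$. This gives the claims about $\Omega_0$, $g_x$ and $p$. The projection $\Pi$ is smooth on $R$ and takes the same value at $x$ and $x+Q(x)h$. Hence $\Pi(y)-\Pi(x)=O(\rho\sqrt t)$. As $\Lambda(x)^{-1}$ has norm at most $t^{-1/2}$, we get $\Lambda(x)^{-1}\Lambda(y)=I+O(\rho)$, uniformly in $t$. The comparison of $A_t(x)$ and $A_t(y)$ follows from the continuity of $A$. For the last claim, $y\in x+jF_x$ implies $x\in y+j(1+\delta)^{1/2}F_y$ and $|F_x|\ge(1+\delta)^{-d/2}|F_y|$.
\end{pf}

Let $\cA_n$ be the event that $\PP_n(E)\ge P(E)/2$ for every ellipsoid $E\subset\Omega$ with $n|E|\ge2^{-d}C_0\log n$. Ellipsoids form a Vapnik--Chervonenkis class, with polynomial shatter coefficients $\mathsf s(n)$. The relative deviation inequality (Boucheron, Bousquet and Lugosi, 2005, Theorem 5.1) states that
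\[
\Pr\Big\{\sup_E\frac{P(E)-\PP_n(E)}{\sqrt{P(E)}}>\eta\Big\}\le4\,\mathsf s(2n)\,e^{-n\eta^2/4}.
\]
So we can fix $C_0$ such that $\Pr(\cA_n^c)\le Cn^{-10}$.

\begin{lem}\label{L:sup}
Suppose that $\cA_n$ occurs. Let $E$ be a centered ellipsoid with $x+4E\subset\Omega$ and $n|E|\ge C_0\log n$. If $u+\gamma$ is convex on $x+4E$ for some function $\gamma$ with $|\gamma|\le\eta$, then for $q\in[1,2]$,
\[
\sup_{x+2E}|u|^q\le C\big\{\eta^q+|E|^{-1}\PP_n(|u|^q\one_{x+4E})\big\}.
\]
\end{lem}
\begin{pf}{Lemma~\ref{L:sup}}
Use affine coordinates in which $x+E=B$. Let $f=u+\gamma$, and let $a^q$ be the expression in braces. Every ball of radius $1/2$ in $4B$ contains at least $cn|E|$ design points, and hence one at which $|f|\le Ca$. For $y\in3B$, we have $f\ge f(y)$ on a half-space through $y$, and this half-space contains such a ball. So $f\le Ca$ on $3B$. For $y\in2B$, choose a design point $z$ with $|z-y|<1/2$ and $|f(z)|\le Ca$. Then $f(y)\ge2f(z)-f(2z-y)\ge-Ca$.
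\end{pf}

Let $\cF$ be the class of convex functions on $2B$ that are bounded by one in absolute value. On $B$ they are uniformly Lipschitz. By Bronshtein (1976), their $\delta$-entropy in the uniform norm on $B$ is at most $C\delta^{-d/2}$.

\begin{lem}\label{L:chain}
Let $(U_i,a_i)$, $i\le n$, be IID in $\RR^d\times\RR$, and put $\alpha=n\EE|a_1|\one_B(U_1)$ and $\beta=n\EE a_1^2\one_B(U_1)$. Let $\mathcal G$ be a class of functions on $B$, bounded by one, whose $\delta$-entropy in the uniform norm is at most $C\delta^{-\gamma}$. Let $\Xi$ be the supremum over $f\in\mathcal G$ of the centered sum $\sum_ia_if(U_i)\one_B(U_i)$, or of its absolute value. Then $\Var\Xi\le2\beta$, and for $n\ge2$,
\[
\EE\Xi\le C_\gamma\times\begin{cases}\beta^{1/2},&\gamma<2,\\ \alpha/n+\beta^{1/2}\log n,&\gamma=2,\\ \alpha^{1-2/\gamma}\beta^{1/\gamma},&\gamma>2.\end{cases}
\]
\end{lem}
\begin{pf}{Lemma~\ref{L:chain}}
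The variance bound is the Efron--Stein inequality. Symmetrize, chain conditionally down to level $\delta\in(0,1]$, and apply Jensen's inequality. This gives
\[
\EE\Xi\le C\Big\{\delta\alpha+\beta^{1/2}\Big(1+\int_\delta^1s^{-\gamma/2}ds\Big)\Big\}.
\]
In the three cases take $\delta\to0$, $\delta=1/n$ and $\delta=(\beta^{1/2}/\alpha)^{2/\gamma}$. If the last value exceeds one, use $\EE\Xi\le2\alpha$ instead.
\end{pf}

We now decompose $\GG_n$ over the first family. Let $D=\{x\in\Omega_0:N_x\ge C_0\log n\}$ and $\pi_n=\omega^{-1}\int_{\Omega^\circ\setminus D}\varphi_x\,dx$. Then $0\le\pi_n\le1$ and
\begin{equation}\label{E:unity}
1=\pi_n+\int_D\frac{\varphi_x}\omega\,dx\quad\text{on }\Omega^\circ,\qquad
\int\pi_n\le C|\Omega\setminus D|\le Ct^{\max(d,4)/2}(\log n)^d,
\end{equation}
by \eqref{E:V} and Lemma~\ref{L:E}. For $u\in\cK_n$ put $s_x(u)=\sup_{x+2E_x}|u|$. Lemma~\ref{L:sup} with $\gamma=g_x/t$, together with Lemma~\ref{L:E}(b), shows that on $\cA_n$,
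\begin{equation}\label{E:s}
\int_Ds_x(u)^2\,dx\le C(1+\|u\|_n^2).
\end{equation}

Let $|\psi|\le1$ be non-random. For $x\in D$, map $x+E_x$ affinely onto $B$, and let $U_i$ be the image of $X_i$. Let $\Xi_x$ be the absolute supremum in Lemma~\ref{L:chain} for $\mathcal G=\cF$ and $a_i=\eps_i(\psi/\omega)(X_i)$. Put
\[
\tau_x=\frac{\Xi_x}{tN_x},\qquad\tau_0^2=\frac1{nt^2}\sum_i\eps_i^2\pi_n(X_i).
\]
On $x+2E_x$, the function $u$ is the difference of the convex functions $u+g_x/t$ and $g_x/t$. Hence $|\GG_n(\varphi_x\psi u/\omega)|\le\tau_x(s_x(u)+2)$. Also $|\GG_n(\pi_n\psi u)|\le\tau_0\|u\|_n$. So on $\cA_n$, for all $u\in\cK_n$,
\begin{equation}\label{E:master}
|\GG_n(\psi u)|\le C\Big\{\tau_0+\Big(\int_D\tau_x^2\,dx\Big)^{1/2}\Big\}(1+\|u\|_n).
\end{equation}

\begin{pf}{Proposition~\ref{P:coarse}}
(a) Since $d\ge5$, \eqref{E:unity} gives $\EE\tau_0^2\to0$. Put $\bar\psi_x=\int\varphi_x|\psi_n|\le1$. In Lemma~\ref{L:chain} we have $\alpha,\beta\le CN_x\bar\psi_x$. Using Lemma~\ref{L:E}(c), we obtain
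\[
\EE\tau_x\le CV(x)^{-2/d}\bar\psi_x^{1-2/d},\qquad
\Var\tau_x\le\frac C{t^2N_x}\le CV(x)^{-4/d}(\log n)^{4/d-1}.
\]
Thus $\int_D\Var\tau_x\,dx\to0$. Choose $a\in(4/d,1)$. Since $\int V^{-a}<\infty$ and $\int\bar\psi_x\,dx\le C\int|\psi_n|$, H\"older's inequality gives
\[
\int_D(\EE\tau_x)^2dx\le C\Big(\int|\psi_n|\Big)^{2\theta},\qquad 2\theta=1-\frac4{ad}.
\]
Now apply \eqref{E:master}.

(b) Use the cells $F_x$ with $A=I$. The function $u-u_0+\gamma$ is convex on $x+4F_x$ for $\gamma=g_x/t+C_{u_0}|\cdot-x|^2$, and there $|\gamma|\le C'_{u_0}\rho^2$. Bound $(u-u_0)(x)^2$ by Lemma~\ref{L:sup}, integrate over $x\in W$ using Lemma~\ref{L:F}, and take $\rho$ small.

(c) By Lemma~\ref{L:E}, $\pi_n$ vanishes on the support of $b$ for large $n$. Apply the decomposition \eqref{E:unity} to $(\PP_n-P)(bu)$, now with $a_i=(b/\omega)(X_i)$. The cell at $x$ contributes at most $N_x^{-1}\Xi_x(s_x(u)+2)$, and
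\[
\EE(\Xi_x/N_x)^2\le C_bN_x^{-4/d}\le C_b(\log n)^{-4/d}.
\]
The claim follows from \eqref{E:s}.
\end{pf}

\subsection{Appendix II: the local problem}
In this appendix and the next, $d\ge5$. The classes $\cD(O,A)$ are separable in the uniform norm. We select near-maximizers measurably, by taking the first suitable term of a fixed dense sequence. Elements of $\cD(B,I)$ are bounded by one, and are differences of two elements of $2\cF$.

\begin{lem}\label{L:kappa}
We have $0<\kappa<\infty$ and $\Gamma(O,A,\lambda)\le\kappa\lambda^{1-2/d}(\det A)^{1/d}|O|$. Moreover, $\lambda^{2/d-1}\Gamma(B,I,\lambda)\to\kappa|B|$ as $\lambda\to\infty$.
\end{lem}
\begin{pf}{Lemma~\ref{L:kappa}}
A linear change of variables gives
\[
\Gamma(O,A,\lambda)=s^{-2}\,\Gamma(sA^{1/2}O,I,1),\qquad s^d=\lambda(\det A)^{-1/2}.
\]
This proves the inequality. Conditioning on the number of points and using Lemma~\ref{L:chain}, we get $\Gamma(B,I,\lambda)\le C\lambda^{1-2/d}$. Equivalently, $\Gamma(sB,I,1)\le Cs^d$.

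Let $O\subset s_0B$ and $s>s_0$. For $x\in(s-s_0)B$, choose a near-maximizer $w_x\in\cD(x+O,I)$, and put $w=|O|^{-1}\int w_x\,dx$. Since $D^2w_x\ge-I\one_{x+O}$, we have $D^2w\ge-I$, so $w\in\cD(sB,I)$. Taking expectations,
\[
\Gamma(sB,I,1)\ge|(s-s_0)B|\,\Gamma(O,I,1)/|O|.
\]
Hence $\Gamma(sB,I,1)/|sB|\to\kappa$, and $\kappa<\infty$. Finally, $\cD(B,I)$ contains $\pm w$ for a small smooth bump $w$, so $\kappa>0$.
\end{pf}

In the next two lemmas, $U_1,\dots,U_n$ are IID, independent of the errors, with a density $p_n$ that may change arbitrarily with $n$. We let $N=N_n\to\infty$. Since the sequences are arbitrary, the conclusions hold uniformly over $p_n$.

\begin{lem}\label{L:depois}
\begin{enumerate}[(a)]
\item If $np_n\le N$ on a measurable subset $O'$ of a fixed ellipsoid $O$, then
\[
\EE\sup_{w\in\cD(O,A)}\sum_{U_i\in O'}\eps_iw(U_i)\le(\kappa+o(1))N^{1-2/d}(\det A)^{1/d}|O|.
\]
\item If $np_n\ge N$ on $B$, then $\EE\sup_{w\in\cD(B,I)}\sum_i\eps_iw(U_i)\ge(\kappa-o(1))N^{1-2/d}|B|$.
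\end{enumerate}
\end{lem}
\begin{pf}{Lemma~\ref{L:depois}}
Given the points, the expected supremum is non-negative. By Jensen's inequality, it increases when points with independent centered errors are added. Extend the sample to an infinite IID sequence, and let $\delta\in(0,1)$.

For (a), take an independent Poisson variable $n'$ with mean $(1+\delta)n$. Those of the first $n'$ points that lie in $O'$ can be enlarged to a Poisson process of intensity $(1+\delta)N$. So the left-hand side is at most $\Gamma(O,A,(1+\delta)N)/\Pr(n'\ge n)$.

For (b), let $n'$ have mean $(1-\delta)n$. The first $n'$ points contain a Poisson process of intensity $(1-\delta)N$ on $B$. So the left-hand side is at least $\Gamma(B,I,(1-\delta)N)-\sigma\EE n'\one_{\{n'>n\}}$, and the last term tends to zero.

In both cases, apply Lemma~\ref{L:kappa} and let $\delta\to0$.
\end{pf}

The next lemma shows that the same constant governs convex functions with no boundary condition. We write $\Delta f(B)$ for the mass that the distributional Laplacian of $f$ gives to $B$.

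\begin{lem}\label{L:local}
Suppose that $np_n\le N$ on $B$, and let
\[
Z=\sup_{f\in\cF}\Big\{N^{2/d-1}\sum_{U_i\in B}\eps_if(U_i)-\frac\kappa d\,\Delta f(B)\Big\}\ge0.
\]
Then $\EE Z^2\to0$.
\end{lem}
\begin{pf}{Lemma~\ref{L:local}}
The class $\cF$ is compact for locally uniform convergence on $2B$. The map $f\mapsto\Delta f(B)$ is bounded and lower semicontinuous on it. Fix $\delta\in(0,1/2)$. We shall show that each $g\in\cF$ has a neighborhood $\mathcal O$ in $\cF$ such that
\begin{equation}\label{E:nbhd}
\limsup_nN^{2/d-1}\,\EE\sup_{f\in\mathcal O}\sum_{U_i\in B}\eps_if(U_i)\le\frac\kappa d\,\Delta g(B)+C\delta^{1-2/d}.
\end{equation}
This suffices. Indeed, we may shrink $\mathcal O$ so that $\Delta f(B)\ge\Delta g(B)-\delta$ on it. The normalized supremum in \eqref{E:nbhd} has variance at most $CN^{4/d-1}\to0$, by Lemma~\ref{L:chain}. A finite subcover then gives $\limsup(\EE Z^2)^{1/2}\le C\delta^{1-2/d}$.

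By Alexandrov's theorem (Evans and Gariepy, 1992, Section 6.4), at almost every $x$ the function $g$ has a second-order Taylor polynomial $q_x$. Its Hessian $A_x\ge0$ is the density of the absolutely continuous part of $D^2g$. Fix such an $x$, and write $B_s$ for the ball of radius $s$ about $x$.

Suppose that $f$ is convex and $|f-q_x|\le2\eta s^2$ on $B_{2s}$, with $\eta\le1/4$. Since $D^2(f-q_x)\ge-A_x$, we have $|\nabla(f-q_x)|\le(4+\|A_x\|)\sqrt\eta\,s$ on $B_{3s/2}$. Let $\chi$ be a smooth cut-off with values in $[0,1]$, equal to one on $B_s$ and supported in $B_{(1+\delta)s}$, whose $j$th derivatives are $O((\delta s)^{-j})$. By the product rule, there is an $\eta=\eta(x,\delta)>0$, independent of $s$, for which
\begin{equation}\label{E:cut}
\chi\cdot(f-q_x)\in\cD(B_{(1+\delta)s},A_x+\delta I).
\end{equation}

For almost every $x\in B$ and all small $s$, we have $B_{2s}\subset B$, $|g-q_x|\le\eta(x,\delta)s^2$ on $B_{2s}$, and $|B_s|\tr A_x\le\Delta g(B_s)+\delta|B_s|$. By Vitali's covering theorem, finitely many disjoint balls of this kind cover $B$ up to a set of volume at most $\delta$. Let $\mathcal O$ consist of the $f\in\cF$ for which $\sup_B|f-g|$ is less than the smallest of the corresponding numbers $\eta s^2$.

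On each ball, subtracting $q_x$ does not change the expected supremum. So \eqref{E:cut} and Lemma~\ref{L:depois}(a) bound the normalized contribution of that ball by
\[
(\kappa+o(1))(1+\delta)^d\det(A_x+\delta I)^{1/d}|B_s|\le(\kappa+o(1))(1+\delta)^d\Big(\frac{\tr A_x}d+\delta\Big)|B_s|.
\]
The uncovered set contributes at most $C\delta^{1-2/d}$, by Lemma~\ref{L:chain}. Summing gives \eqref{E:nbhd}.
\end{pf}

\subsection{Appendix III: sharp bounds and approximation}
We pass from the local problem to the global one by averaging over the overlapping cells $F_x$. This avoids having to tile $\Omega$ with cells whose orientation varies. For $x\in W$, put $T=\rho A_t(x)^{1/2}$ and $U_i=T^{-1}(X_i-x)$. Since $n^{-2/d}=t^{1+k/d}$, for any $a>0$ we have
\begin{equation}\label{E:scale}
\frac{\rho^2(an\det T)^{1-2/d}}{nt\det T}=a^{1-2/d}(\det A(x))^{-1/d}.
\end{equation}

\begin{pf}{Proposition~\ref{P:upper}}
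Note that $e(S)>0$. Choose a compact $W\subset\Omega_0$ with $|\Omega\setminus W|\le2e(S)$, on which $d(\det S)^{1/d}>\kappa p^{1-2/d}$. If there is no such non-empty set, then $e(S)=|\Omega|$ and Proposition~\ref{P:coarse}(a) suffices, because the two integrals in the statement have a non-negative sum. Choose $\delta$ so small that
\[
(1+\delta)^{d+2}\kappa p^{1-2/d}\le d(\det S)^{1/d}\ \text{ on }W,\qquad(1+\delta)^d-1\le\min(1,e(S)).
\]
Take $A=S$, and fix $\rho$ as in Lemma~\ref{L:F}.

For $u\in\cK_n$, the measure $\mu=D^2u+H/t$ is non-negative. The function $f(z)=(u+g_x/t)(x+Tz)$ is convex on $2B$, and
\[
\Delta f(B)=\frac{\rho^2}{\det T}\int_{x+F_x}\tr\big(A_t(x)\,d\mu\big).
\]
Apply Lemma~\ref{L:local} to $f/\sup_{2B}|f|$, with $N=(1+\delta)p(x)\,n\det T$. By \eqref{E:scale} and the choice of $\delta$,
\[
\frac{\GG_n(u\one_{x+F_x})}{|F_x|}\le\frac{(1+\delta)^{-d-1}}{|F_x|}\int_{x+F_x}\tr\big(A_t(x)\,d\mu\big)+Z_x'\Big(1+\sup_{x+2F_x}|u|\Big).
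\]
Here $Z_x'$ is a constant multiple, depending on $S$ and $\rho$, of the variable $Z$ for this cell, plus $|\GG_n(\one_{x+F_x}g_x/t)|/|F_x|$. The latter term has second moment $O(1/(nt^2|F_x|))=O(t^{d/2-2})$. Thus $\sup_{x\in W}\EE(Z_x')^2\to0$.

Integrate over $x\in W$, and put $\psi_n=\int_W\one_{x+F_x}|F_x|^{-1}dx$. By Lemma~\ref{L:F}, $A_t(x)\le(1+\delta)A_t(y)$ on each cell and $\psi_n\le(1+\delta)^d$. Lemmas~\ref{L:F} and~\ref{L:sup} control the suprema, as in \eqref{E:s}. We obtain
\[
\GG_n(\psi_nu)\le\int\tr(\Lambda S\Lambda\,d\mu)+\zeta_n(1+\|u\|_n).
\]
Since $\Lambda H\Lambda=tH$, this integral equals the sum of the two integrals in the statement.

Finally, $|1-\psi_n|\le1$ and $\int\psi_n=|W|$. Therefore
\[
\int_\Omega|1-\psi_n|\le|\Omega\setminus W|+2\{(1+\delta)^d-1\}|\Omega|\le Ce(S).
\]
Proposition~\ref{P:coarse}(a) bounds the remaining term $\GG_n((1-\psi_n)u)$.
\end{pf}

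\begin{pf}{Proposition~\ref{P:lower}}
Write $u=u_1+\eta|x|^2$. The field $h=H+Q\,D^2u\,Q$ is continuous and positive definite on $R\cap\Omega$. Put $A=h^{-1}$. Choose a compact $W\subset\Omega_0$ that carries all but $\delta/2$ of the integral $J(u)$. Choose a compact $W'\subset R\cap\Omega$ containing the support of $u_1$ and a neighborhood of $W$. Let $\delta'\in(0,1)$. Fix $\rho$ as in Lemma~\ref{L:F} for $\delta'$, so small that $\rho^2\le\delta$ and that all the cells lie in a compact subset of $W'\cap\Omega^\circ$.

On $W'$, the matrix $\Lambda(D^2u+H/t)\Lambda=\Lambda D^2u\Lambda+H$ converges uniformly to $h$. Off $W'$ we have $D^2u=2\eta I$. So for large $n$,
\begin{equation}\label{E:room}
D^2u+H/t\ge(1+\delta')^{-1}A_t^{-1}\one_{W'}.
\end{equation}

For $x\in W$, choose $\tilde w_x\in\cD(B,I)$ for which $\sum_i\eps_i\tilde w_x(U_i)$ is within one of its supremum. Put
\[
w^x(y)=\rho^2\tilde w_x\big(T^{-1}(y-x)\big),\qquad w_n=(1+\delta')^{-d-2}\int_W\frac{w^x}{|F_x|}\,dx.
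\]
Then $D^2w^x\ge-A_t(x)^{-1}\one_{x+F_x}$. By Lemma~\ref{L:F}, $|w_n|\le\rho^2$ and $D^2w_n\ge-(1+\delta')^{-1}A_t^{-1}\one_{W'}$. In view of \eqref{E:room}, $u+w_n\in\cK_n$.

Apply Lemma~\ref{L:depois}(b) with $N=p(x)\,n\det T/(1+\delta')$, and use \eqref{E:scale}. Uniformly in $x\in W$,
\[
\frac{\EE\,\GG_n(w^x)}{|F_x|}\ge(\kappa-o(1))\Big(\frac{p(x)}{1+\delta'}\Big)^{1-2/d}(\det h(x))^{1/d}.
\]
Since $\EE\,\GG_n(u)=0$, the result follows by integrating over $W$ and choosing $\delta'$ small.
\end{pf}

\begin{pf}{Lemma~\ref{L:approx}}
Let $u\in\cK$. It suffices to find $u_j\in C^\infty(\Omega)$, each supported in a compact subset of $R\cap\Omega$, such that $u_j\to u$ in $L^2$ and $Q\,D^2u_j\,Q\ge h_j\ge0$, where $h_j\to h_u$ in measure. Then $u_j+|x|^2/j\in\cU$, and Fatou's lemma gives $\liminf M(u_j+|x|^2/j)\ge M(u)$.

We first work near one leaf. Fix $x_0\in\Omega_0$, and take coordinates $(y,z)\in\RR^k\times\RR^{d-k}$ in which $x_0=0$ and $\ker H(0)=\{y=0\}$. Choose $s>0$ so small that for $|y|\le2s$, the point $(y,0)$ lies in $\Omega_0$ and its leaf is the part in $U$ of a graph
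\[
z\mapsto\Psi(y,z)=(y+\Theta(y)z,\,z),
\]
with $\Theta$ smooth. Let $G=\{(y,z):|y|\le s,\ \Psi(y,z)\in\Omega\}$. The point at which $x+\ker H(x)$ meets $\{z=0\}$ depends smoothly on $x$ near $\Psi(G)$. This provides a smooth inverse, so $\Psi$ is a diffeomorphism near $G$.

Since $\Psi$ is affine in $z$,
\[
D_z^2(u\circ\Psi)=(\partial_z\Psi)^T\{(Q\,D^2u\,Q)\circ\Psi\}\,\partial_z\Psi\ge0.
\]
Let $\tilde h$ be the absolutely continuous density of this measure. For $\lambda\in(0,1)$, convexity of $\Omega$ shows that $\{(y,\lambda z):(y,z)\in G\}$ is a compact subset of $\Psi^{-1}(\Omega_0)$. So for a mollifier $\phi$ with sufficiently small support, the function
\[
(y,z)\mapsto\{(u\circ\Psi)*\phi\}(y,\lambda z)
\]
is smooth near $G$. Its Hessian in $z$ is at least $\lambda^2(\tilde h*\phi)(y,\lambda z)$. Let the support of $\phi$ shrink, and then let $\lambda\to1$. These functions converge to $u\circ\Psi$ in $L^2(G)$, and the lower bounds converge to $\tilde h$ in measure. This gives the required approximation on $\Psi(G)$.

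To glue such approximations, note that there is a ball $O$ about $\nabla r_0(x_0)$ such that $x\in\Omega$ and $\nabla r_0(x)\in O$ imply $x\in\Psi(\{|y|<s/2\})$. Indeed, suppose that $x_j\in\Omega$ and $\nabla r_0(x_j)\to\nabla r_0(x_0)$. By Lemma~\ref{L:leaf}, every limit point of $x_j$ lies on the leaf of $x_0$. Hence $x_j\in R$ eventually and $Q(x_j)\to Q(x_0)$, so the leaf of $x_j$ meets $\{z=0\}$ at a point tending to $x_0$.

Given a compact $W\subset\Omega_0$, cover $\nabla r_0(W)$ by finitely many such balls. Take smooth functions $\chi_l\ge0$ supported in them, with $\sum_l\chi_l\le1$ and with equality on $\nabla r_0(W)$. Multiply the local approximations by $\chi_l\circ\nabla r_0$ and add them. These factors are constant on leaves, so they commute with the operator $u\mapsto Q\,D^2u\,Q$. The sums are smooth on $\Omega$, have compact support in $R\cap\Omega$, and approximate $u$ and $h_u$ multiplied by $\sum_l\chi_l\circ\nabla r_0$. Let $W$ increase to $\Omega_0$ and take a diagonal sequence.
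\end{pf}

\subsection{Appendix IV: dimensions at most four}
\begin{pf}{Theorem~\ref{T:low}}
Use \eqref{E:master} with $\psi=1$. By \eqref{E:unity}, $\EE\tau_0^2\le C(\log n)^d$. If $d\le3$, Lemmas~\ref{L:E}(c) and~\ref{L:chain} give, for $x\in D$,
\[
\EE\tau_x^2\le\frac C{t^2N_x}\le C\min\{V(x)^{-1},t^{-2}\}.
\]
By \eqref{E:V}, the integral of this bound is at most $C(\log n)^d$. If $d=4$, there is an additional factor $(\log n)^2$. On $\cA_n$, the inequality $\frac12\|\hat u_n\|_n^2\le\GG_n(\hat u_n)$ gives
\[
\|\hat u_n\|_n^2\le C\Big(1+\tau_0^2+\int_D\tau_x^2\,dx\Big).
\]
The event $\cA_n^c$ is handled as in \eqref{E:UI}.
\end{pf}

\begin{pf}{Theorem~\ref{T:rootn}}
Here $t=n^{-1/2}$, the function $u=\hat u_n$ is convex, and the cells $E_x$ do not depend on $n$. Let $\vartheta=4/5$, $q=1+\vartheta$ and $a=(\PP_n|u|^q)^{1/q}$. We work on $\cA_n$, with $n$ large. By Lemma~\ref{L:sup} with $\gamma=0$, we have $\sup_W|u|\le C_Wa$ for every compact $W\subset\Omega^\circ$. Convexity gives the same bound for the subgradients. So it suffices to show that $a=O_p(1)$, and we may assume that $a>0$.

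The bound on one interior ball and convexity imply that $u\ge-C_1a$ on all of $\Omega$. Put $f=u+2C_1a\ge C_1a$. For small $\eta>0$, the map $s\mapsto s-\eta s^\vartheta$ is convex and increasing on $[C_1a,\infty)$. Hence $u-\eta f^\vartheta\in\cK_n$. Adding a constant to $u$ is also allowed. Optimality of $u$ therefore gives
\begin{equation}\label{E:power}
\PP_n(uf^\vartheta)\le\GG_n(f^\vartheta),\qquad\PP_nu=\GG_n(1)=O_p(1).
\end{equation}

We bound $\GG_n(f^\vartheta)$ using \eqref{E:unity}. By H\"older's inequality,
\[
|\GG_n(\pi_nf^\vartheta)|\le\sqrt n\,\Big\{\frac1n\sum_i|\eps_i|^q\pi_n(X_i)\Big\}^{1/q}(\PP_nf^q)^{\vartheta/q}=o_p(1)\,a^\vartheta,
\]
because $\int\pi_n\le C(\log n)^d/n$ and $q<2$. On the cells, we use the class $\{g^\vartheta:g\in\cF,\ g\ge0\}$. Its entropy exponent is $d/(2\vartheta)<2$. Lemma~\ref{L:chain} gives $|\GG_n(\varphi_xf^\vartheta/\omega)|\le\tau_x's_x(f)^\vartheta$, with $\EE(\tau_x')^2\le C/V(x)$. Thus
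\[
\EE\int_D(\tau_x')^q\,dx\le C\int V^{-q/2}<\infty.
\]
Lemmas~\ref{L:E}(b) and~\ref{L:sup} give $\int_Ds_x(f)^q\,dx\le Ca^q$. By H\"older's inequality again, $\GG_n(f^\vartheta)\le O_p(1)\,a^\vartheta$.

For the left-hand side of \eqref{E:power}, let $f_1,f_2$ be the values of $f$ at two independent draws from $\PP_n$. Write $\mathsf E$ and $\|\cdot\|_q$ for the expectation and norm over these draws. Then
\[
\PP_n(uf^\vartheta)=\tfrac12\mathsf E(f_1-f_2)(f_1^\vartheta-f_2^\vartheta)+\PP_nu\cdot\PP_nf^\vartheta.
\]
The mean value theorem and H\"older's inequality give
\[
\mathsf E(f_1-f_2)(f_1^\vartheta-f_2^\vartheta)\ge\vartheta\,\mathsf E\frac{(f_1-f_2)^2}{(f_1+f_2)^{1-\vartheta}}\ge\vartheta\,\frac{\|f_1-f_2\|_q^2}{\|f_1+f_2\|_q^{1-\vartheta}}.
\]
Here $\|f_1+f_2\|_q\le Ca$, and $\|f_1-f_2\|_q\ge a-|\PP_nu|$ by Jensen's inequality. So either $a\le2|\PP_nu|$, or
\[
ca^{1+\vartheta}\le\PP_n(uf^\vartheta)+C|\PP_nu|\,a^\vartheta\le O_p(1)\,a^\vartheta.
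\]
In both cases $a=O_p(1)$.
\end{pf}

\end{document}
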